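\documentclass[onecolumn,11pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bft}{\mathbf{t}}

\begin{document}
\title{How Few Sums Can a Set with All Differences Have?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A family of codes over $\ZZ_q$, called branching quasi group codes, is constructed and applied to a problem of Haight and Ruzsa. The problem asks for the largest $\delta_k$ such that a set with $\cA-\cA=\ZZ_q$ can have a $k$-fold sumset of size $q^{1-\delta_k+o(1)}$. It was known that $\delta_k$ lies between the reciprocal of a tower function and $2^{-k}$. We prove that $\delta_k\ge(16k^5)^{-k}$, and hence that $\delta_k=\exp(-k^{1+o(1)})$. It follows that the largest order of a difference basis of $\ZZ_q$, as an additive basis, is $(\log\log q)^{1+o(1)}$. For sets containing a translate of every $\ell$-element set, the corresponding exponent is shown to have exact order $\ell^{-k}$ for each fixed $k$. Two further problems are treated. The exponent $3$ in Ruzsa's sum-difference inequality is proved to be optimal. For every $\epsilon<1$, polylogarithmic supports are proved to be necessary for $\epsilon$-well-supported Nash equilibria.
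\end{abstract}

\section{Introduction}
\IEEEPARstart{T}{he} usual tools for comparing the sums and the differences of a set are the inequalities of Pl\"unnecke and Ruzsa \cite{TaoVu}. They show that a set with many differences has many sums. Call $\cA\subseteq\ZZ_q$ a \emph{difference basis} if $\cA-\cA=\ZZ_q$. The $k$-fold sumset of a difference basis satisfies $|k\cA|\ge q^{1-2^{-k}}$ \cite{Ruzsa16}. One might therefore expect a bounded number of summands to cover the whole group.

Haight \cite{Haight} showed in 1973 that this expectation is false. For every $k$ there is a difference basis of some $\ZZ_q$ with $k\cA\ne\ZZ_q$. Ruzsa \cite{Ruzsa16} strengthened this to a power saving. He proved that the smallest $k$-fold sumset of a difference basis has size $q^{1-\delta_k+o(1)}$, where
\begin{equation}\label{eq:known}
0<\delta_k\le 2^{-k}.
\end{equation}
The case $k=2$ has been studied in \cite{FP,HRY,Ruzsa08}. Nathanson \cite{Nathanson} and, recently, Kravitz \cite{Kravitz} carried the construction over to other pairs of linear forms.

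The two sides of \eqref{eq:known} are very far apart. The construction of Haight and Ruzsa enlarges the group in $k$ stages. Each stage spends new coordinates on every tuple of elements of the previous group, and so costs an exponentiation. The resulting lower bound on $\delta_k$ is the reciprocal of a tower function of $k$. To our knowledge, no better bound has appeared for large $k$. This raises the following question: Does $\delta_k$ decay roughly exponentially, or do sumsets fill the group much faster than the classical inequalities predict?

We show that the first alternative holds. The construction can be written in a form resembling the quasi group codes (QGC) of Heidari, Shirani and Pradhan \cite{HSP}. A QGC is the image of a restricted index set under a generator matrix. Sums of codewords are analyzed on the indices, one coordinate at a time, and so the index set controls how far the code is from being closed under addition. In \cite{HSP}, a time-sharing variable $Q$ specifies the restriction placed on each coordinate, and it is fixed in advance. Here the rule for each coordinate is computed from the message by a decision tree. We call the resulting codes \emph{branching QGCs}.

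Two ingredients are due to Haight and Ruzsa. The first is to assign one translate to each prescribed difference. The second is to group the summands that come from the same difference and make each group cancel. What is new is the way the groups are found. Each step of the tree reads a single bit and splits a single group, and all other groups are inherited. This replaces the tower by a tree with $k^{O(k)}$ nodes. The codes are applied to the following problems.

\paragraph*{\bf Sums of a Difference Basis}
Our main result is that
\[
(16k^5)^{-k}\le\delta_k\le2^{-k}.
\]
Thus $\log(1/\delta_k)=k^{1+o(1)}$. The two bounds on $\log(1/\delta_k)$ still differ by a factor of order $\log k$, and we do not remove this factor. The theorem is proved more generally for sets that contain a translate of every $\ell$-element set. For each fixed $k$, the saving in the exponent is then determined up to a constant factor, uniformly in $\ell$.

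\paragraph*{\bf The Sum-Difference Inequality}
Ruzsa's inequality states that $|\cA-\cB|\le|\cA+\cB|^3/(|\cA||\cB|)$ \cite{TaoVu}. For a single set, the optimal exponent relating sums and differences is $2$ in both directions \cite{HRY,LinLi}. We show that for two sets the exponent $3$ cannot be lowered.

\paragraph*{\bf Supports of Approximate Equilibria}
For $\epsilon<2/3$, some $q\times q$ games require supports of size $\Omega((\log q)^{1/3})$ in every $\epsilon$-well-supported equilibrium \cite{ANSV}. For $2/3\le\epsilon<1$, Haight's theorem was used in \cite{AHLNVW} to show that bounded supports do not suffice. We obtain a polylogarithmic lower bound for every $\epsilon<1$.

Section \ref{sec:prelim} fixes the notation. Section \ref{sec:codes} defines branching QGCs, and Section \ref{sec:props} proves their covering and packing properties. The three problems are treated in Sections \ref{sec:haight}, \ref{sec:sumdiff} and \ref{sec:games}. Section \ref{sec:concl} is the conclusion.

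\section{Preliminaries}\label{sec:prelim}
\subsection{Notations}
Logarithms are to base $2$. The set $\{a,a+1,\dots,b\}$ is written $[a:b]$, and vectors are set in bold. The set of all sums of $k$ elements of $\cA$, with repetitions allowed, is $k\cA$. We put $0\cA=\{0\}$.

A base $M$ is fixed in Section \ref{sec:codes}. The \emph{digit} of an integer $x$ at position $v\ge0$ is
\[
x(v)\triangleq\lfloor x/M^v\rfloor \bmod M\ \in[0:M-1].
\]
This definition also applies to negative $x$. The map $x\mapsto(x(0),\dots,x(n-1))$ induces a bijection from the residues modulo $M^n$ onto $[0:M-1]^n$.

\subsection{Definitions}
The next notion is the one studied in \cite{ABS,Shkredov}.

\begin{definition}[Universal Sets]
A set $\cA\subseteq\ZZ_q$ is $\ell$-universal if for all $f_1,\dots,f_\ell\in\ZZ_q$ there is a $z\in\ZZ_q$ such that $f_t-z\in\cA$ for every $t\in[1:\ell]$.
\end{definition}

A set is $2$-universal exactly when it is a difference basis. Every translate of an $\ell$-universal set is $\ell$-universal.

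We use the terminology of \cite{HSP}, with block length one and an arbitrary modulus.

\begin{definition}[Quasi Group Codes]
Let $\mathbf{G}$ be an integer column vector, and let $\cU$ be a set of integer row vectors of the same length. The QGC over $\ZZ_q$ with generator $\mathbf{G}$ and index set $\cU$ is $\cC=\{\mathbf{uG}\bmod q:\mathbf{u}\in\cU\}$.
\end{definition}

\section{Branching Quasi Group Codes}\label{sec:codes}
Fix integers $k,\ell\ge2$, and set
\[
w\triangleq8k^2,\qquad M\triangleq2^w,\qquad N\triangleq(8k^5)^{k-1}.
\]
Each digit consists of $w$ bits, numbered $1,\dots,w$.

A \emph{message} is a vector $\bff=(f_1,\dots,f_\ell)\in[0:q-1]^\ell$. We will choose a shift $\varphi(\bff)$ for every message, and the codewords will be the numbers $f_t-\varphi(\bff)$. The aim is to choose the shifts so that every sum of $k$ codewords has many digits close to zero.

\paragraph*{\bf Construction of the tree}
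We define a rooted tree $\cT$ in which each node $v$ carries a partition $\Pi_v$ of $[1:k]$. The root carries the partition with one block. A node $v$ has one child for each label $(I_0,I_1,j,b)$ such that
\begin{enumerate}
\item $I_0$ and $I_1$ are disjoint nonempty sets whose union is a block of $\Pi_v$,
\item $j\in[1:k]$ and $b\in[1:w]$.
\end{enumerate}
The partition of this child is obtained from $\Pi_v$ by replacing the block $I_0\cup I_1$ with the two blocks $I_0$ and $I_1$. The leaves carry the partition into singletons and have depth $k-1$.

\begin{lem}\label{lem:size}
The number of nodes satisfies $|\cT|\le N$. Moreover, $3kN\le\sqrt M$.
\end{lem}
\begin{proof}
See Appendix \ref{app:size}.
\end{proof}

\paragraph*{\bf Construction of the index set}
Let $R$ be a positive integer. For every $\bft=(t_1,\dots,t_k)\in[1:\ell]^k$, take $R$ copies of $\cT$, and say that these copies have \emph{type} $\bft$. The resulting forest has $n\triangleq R\ell^k|\cT|$ nodes. Number them $0,\dots,n-1$ in any order, so that each node is also a digit position. We assume that $M^n\le q$.

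Consider a tree of type $\bft$. A message $\bff$ selects a block $Q_v(\bff)\in\Pi_v$ at each of its nodes. At the root, the selected block is $[1:k]$. If $v'$ is the child of $v$ with label $(I_0,I_1,j,b)$, then
\begin{equation}\label{eq:Q}
Q_{v'}(\bff)\triangleq
\begin{cases}
Q_v(\bff) & \text{if } Q_v(\bff)\ne I_0\cup I_1,\\
I_\beta & \text{if } Q_v(\bff)=I_0\cup I_1 \text{ and bit } b \text{ of } f_{t_j}(v) \text{ equals }\beta.
\end{cases}
\end{equation}
The selected block determines which digits of the message are averaged at that node. Put
\begin{equation}\label{eq:r}
r_v(\bff)\triangleq\Bigg\lfloor\frac1{|Q_v(\bff)|}\sum_{j\in Q_v(\bff)}f_{t_j}(v)\Bigg\rfloor,
\qquad
\varphi(\bff)\triangleq\sum_{v=0}^{n-1}r_v(\bff)M^v,
\end{equation}
where $\bft$ is the type of the tree containing $v$. Note that $r_v(\bff)\in[0:M-1]$, and so $0\le\varphi(\bff)<q$.

For $t\in[1:\ell]$, define the index vector $\mathbf{u}(\bff,t)\in\ZZ^{n+1}$ by
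\[
u_v(\bff,t)\triangleq f_t(v)-r_v(\bff)\quad\text{for }0\le v<n,
\qquad
u_n(\bff,t)\triangleq\lfloor f_t/M^n\rfloor .
\]

\begin{definition}[Branching QGC]
The $(k,\ell,R)$-branching QGC over $\ZZ_q$ is the QGC with generator $\mathbf{G}=(1,M,\dots,M^n)^{\mathsf T}$ and index set
\[
\cU=\{\mathbf{u}(\bff,t):\ \bff\in[0:q-1]^\ell,\ t\in[1:\ell]\}.
\]
\end{definition}

By construction,
\begin{equation}\label{eq:codeword}
\mathbf{u}(\bff,t)\,\mathbf{G}=f_t-\varphi(\bff).
\end{equation}

\begin{example}
Let $k=\ell=2$, and consider $\mathbf{u}(\bff,1)+\mathbf{u}(\bff',2)$ on a tree of type $(1,2)$. At the root, each message subtracts the rounded mean of its two digits. If the two messages have the same digits there, then the two index entries add up to $0$ or $1$. Otherwise some bit distinguishes the messages. In that case the root has a child at which $\bff$ selects $\{1\}$ and $\bff'$ selects $\{2\}$. Both index entries vanish at this child.
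\end{example}

\section{Properties of Branching Quasi Group Codes}\label{sec:props}
Throughout this section, $\cC$ is the $(k,\ell,R)$-branching QGC over $\ZZ_q$. The first lemma extends the example to any $k$ index vectors.

\begin{lem}\label{lem:cancel}
Let $\bff^1,\dots,\bff^k$ be messages and let $\bft\in[1:\ell]^k$. Then every tree of type $\bft$ contains a node $v$ such that
\[
\sum_{i=1}^k u_v(\bff^i,t_i)\in[0:k-1].
\]
\end{lem}
\begin{proof}
Fix a tree of type $\bft$. Call a node $v$ of this tree \emph{consistent} if $i\in Q_v(\bff^i)$ for every $i\in[1:k]$. Equivalently, $Q_v(\bff^i)$ is the block of $\Pi_v$ that contains $i$. The root is consistent. Let $v$ be a consistent node of maximum depth. We claim that for every block $I\in\Pi_v$,
\begin{equation}\label{eq:agree}
f^{i}_{t_j}(v)=f^{i'}_{t_j}(v)\qquad\text{for all } i,i'\in I \text{ and } j\in[1:k].
\end{equation}
Suppose that \eqref{eq:agree} fails for some $I$ and $j$. Then there is a bit position $b$ for which both of the sets
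\[
I_\beta=\{i\in I:\ \text{bit } b\text{ of } f^i_{t_j}(v)\text{ equals }\beta\},\qquad\beta=0,1,
\]
are nonempty. Let $v'$ be the child of $v$ with label $(I_0,I_1,j,b)$. If $i\notin I$, then $Q_v(\bff^i)\neq I$, and \eqref{eq:Q} gives $Q_{v'}(\bff^i)=Q_v(\bff^i)\ni i$. If $i\in I_\beta$, then $Q_v(\bff^i)=I$, and \eqref{eq:Q} gives $Q_{v'}(\bff^i)=I_\beta\ni i$. Thus $v'$ is consistent, which contradicts the choice of $v$. This proves \eqref{eq:agree}.

For $I\in\Pi_v$, put $\sigma_I=\sum_{j\in I}f^j_{t_j}(v)$. By \eqref{eq:r} and \eqref{eq:agree}, we have $r_v(\bff^i)=\lfloor\sigma_I/|I|\rfloor$ for every $i\in I$. Hence
\[
\sum_{i\in I}u_v(\bff^i,t_i)=\sigma_I-|I|\,\lfloor\sigma_I/|I|\rfloor\in[0:|I|-1].
\]
Summing over the blocks of $\Pi_v$ gives the lemma.
\end{proof}

The next two lemmas show that the code covers every $\ell$-tuple up to a shift, while its $k$-fold sums are packed into a small part of the group.

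\begin{lem}[Covering]\label{lem:cover}
The code $\cC$ is $\ell$-universal.
\end{lem}
\begin{proof}
Represent the given residues by a message $\bff$, and take $z=\varphi(\bff)$. By \eqref{eq:codeword}, every $f_t-z$ is a codeword.
\end{proof}

\begin{lem}[Packing]\label{lem:pack}
The code $\cC$ satisfies $|k\cC|\le3k\ell^kM^{-R/2}\,q$.
\end{lem}
\begin{proof}
Every element of $k\cC$ is the residue modulo $q$ of an integer
\[
s=\sum_{i=1}^k\big(f^i_{t_i}-\varphi(\bff^i)\big),
\]
and this integer satisfies $|s|<kq$. We fix $\bft$ and count the possible values of $s$.

Put $e_v=\sum_iu_v(\bff^i,t_i)$, so that $s=\sum_{v=0}^ne_vM^v$. For $v<n$, we have
\[
s(v)\equiv e_v+c_v\pmod M,
\qquad\text{where }
c_v=\Big\lfloor M^{-v}\sum_{a<v}e_aM^a\Big\rfloor .
\]
Since $|e_a|\le k(M-1)$ for $a<n$, the carry $c_v$ lies in $[-k:k-1]$. Call a digit \emph{small} if it is congruent modulo $M$ to an element of $[-k:2k-2]$. At most $3k$ digits are small. By Lemma \ref{lem:cancel}, each of the $R$ trees of type $\bft$ contains a node $v$ for which $s(v)$ is small.

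The $n$ digits of a uniformly random residue modulo $M^n$ are independent and uniform, and distinct trees use disjoint positions. By Lemma \ref{lem:size}, the fraction of residues with a small digit in each of these $R$ trees is therefore at most
\[
(3kN/M)^R\le M^{-R/2}.
\]
Each residue class modulo $M^n$ contains at most $2kq/M^n+1\le3kq/M^n$ integers of absolute value less than $kq$. So $s$ takes at most $3kqM^{-R/2}$ values. Summing over the $\ell^k$ choices of $\bft$ completes the proof.
\end{proof}

\section{Sums of a Difference Basis}\label{sec:haight}
We now turn to the problem of Haight and Ruzsa.

\begin{definition}
Let $F_{k,\ell}(q)$ be the minimum of $|k\cA|$ over all $\ell$-universal sets $\cA\subseteq\ZZ_q$. Define
\[
\delta_{k,\ell}\triangleq1-\limsup_{q\to\infty}\frac{\log F_{k,\ell}(q)}{\log q},
\qquad\delta_k\triangleq\delta_{k,2}.
\]
\end{definition}

\begin{theorem}\label{thm:main}
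Let $k,\ell\ge2$ and $D=(8k^5\ell)^k$. For every integer $q\ge\ell^D$,
\[
q^{\,1-\ell^{-k}}\le F_{k,\ell}(q)\le q^{\,1-1/D}.
\]
In particular, $(8k^5\ell)^{-k}\le\delta_{k,\ell}\le\ell^{-k}$.
\end{theorem}

The new part of the theorem is the upper bound on $F_{k,\ell}(q)$. The lower bound is due to Ruzsa \cite{Ruzsa16} for $\ell=2$; see \cite{Shkredov} for general $\ell$.

\begin{proof}
The lower bound is proved in Appendix \ref{app:lower} for completeness. We prove the upper bound.

\textbf{Codebook:} Note that $D=8k^5\ell^kN$. Put
\[
x=\frac{\log q}{w\ell^kN},\qquad R=\lfloor x\rfloor .
\]
The assumption $\log q\ge D\log\ell$ gives $x\ge k^3\log\ell\ge8$. Hence $R\ge x/2\ge\log\ell$. By Lemma \ref{lem:size}, we have $wn\le wR\ell^kN\le\log q$, that is, $M^n\le q$. So the $(k,\ell,R)$-branching QGC $\cC$ over $\ZZ_q$ is defined. It is $\ell$-universal by Lemma \ref{lem:cover}.

\textbf{Size of the sumset:} We bound $M^{R/4}$ from below in two ways. Since $R\ge\log\ell$ and $2k^2\ge4k$,
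\[
M^{R/4}=2^{2k^2R}\ge\ell^{2k^2}\ge2^{3k}\ell^k\ge3k\ell^k .
\]
Since $R\ge x/2$,
\[
M^{R/4}\ge2^{wx/8}=q^{1/(8\ell^kN)}\ge q^{1/D}.
\]
Multiplying the two bounds and applying Lemma \ref{lem:pack} gives $|k\cC|\le q^{1-1/D}$.
\end{proof}

\begin{corollary}
We have $\delta_k=\exp(-k^{1+o(1)})$ as $k\to\infty$. For each fixed $k\ge2$, we have $\delta_{k,\ell}=\Theta(\ell^{-k})$ as $\ell\to\infty$.
\end{corollary}

The theorem also shows how many summands are needed to cover the group. Let $h(q)$ be the least $h$ such that $h\cA=\ZZ_q$ for every difference basis $\cA$ of $\ZZ_q$. Haight's theorem says that $h(q)$ is unbounded.

\begin{corollary}\label{cor:order}
As $q\to\infty$,
\[
\Big(\frac15-o(1)\Big)\frac{\log\log q}{\log\log\log q}\le h(q)\le2\log\log q+2 .
\]
\end{corollary}
\begin{proof}
Fix $0<\eta<1/5$, and let $k=\lfloor\eta\log\log q/\log\log\log q\rfloor$. For large $q$ we have $k(4+5\log k)\le\log\log q$. This says that $q\ge2^D$ for $D=(16k^5)^k$. Theorem \ref{thm:main} then gives a difference basis with $k\cA\ne\ZZ_q$, and so $h(q)>k$.

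For the upper bound, let $j=\lfloor\log\log q\rfloor+1$. By Lemma \ref{lem:lower}, every difference basis satisfies $|j\cA|>q/2$. For each $g\in\ZZ_q$, the sets $j\cA$ and $g-j\cA$ must then intersect. Hence $(2j)\cA=\ZZ_q$.
\end{proof}

\begin{remark}
The same saving holds for sets of integers. Take $\ell=2$, and let $\cA\subseteq[0:q-1]$ represent the code in Theorem \ref{thm:main}. Then $|\cA-\cA|\ge q$ and $|k\cA|\le kq^{1-1/D}\le k|\cA-\cA|^{1-1/D}$, where $D=(16k^5)^k$.
\end{remark}

\section{The Sum-Difference Inequality}\label{sec:sumdiff}
Suppose that $|\cA|=|\cB|$ and $|\cA+\cB|=K|\cA|$. Ruzsa's inequality gives $|\cA-\cB|\le K^3|\cA|$. The simplices of \cite{HRY} show that the exponent of $K$ must be at least $2$, and we know of no earlier example that forces a larger one. The next theorem shows that the inequality is sharp up to an absolute constant, for arbitrarily large $K$.

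\begin{theorem}\label{thm:three}
For every integer $m\ge2$, there are finite nonempty sets $\cA,\cB\subset\ZZ$ with $|\cA|=|\cB|$ such that
\[
\frac m2\le\frac{|\cA+\cB|}{|\cA|}\le12m
\qquad\text{and}\qquad
|\cA-\cB|\ge\frac1{1728}\cdot\frac{|\cA+\cB|^3}{|\cA||\cB|}.
\]
\end{theorem}

Each set is the union of a dense part and a thin part. The thin parts carry a codeword in their last coordinate, so that their sum stays small while their difference is large. A set whose sums and differences have very different sizes is used in a similar way by Lin and Li \cite{LinLi} for the one-set problem.

\begin{proof}
Apply Theorem \ref{thm:main} with $k=\ell=2$, $D=2^{18}$ and $q=m^{2D}$. It gives a difference basis $\cC$ of $\ZZ_q$ with $|\cC|\le|\cC+\cC|\le q/m^2$. Let $\cY\subseteq[0:q-1]$ represent $\cC$. As sets of integers,
\[
|\cY|\le q/m^2,\qquad|\cY+\cY|\le2q/m^2,\qquad|\cY-\cY|\ge q .
\]
Put $P=[0:m-1]$, $J=[0:q-1]$ and $O=\{0\}$. In $\ZZ^5$, define $\cA=\cA_0\cup\cA_1$ and $\cB=\cB_0\cup\cB_1$, where
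\begin{align*}
\cA_0&=P\times O\times O\times O\times J, & \cA_1&=O\times P\times P\times O\times\cY,\\
\cB_0&=O\times P\times O\times O\times J, & \cB_1&=P\times O\times O\times P\times\cY .
\end{align*}
Exchanging the first coordinate with the second, and the third with the fourth, maps $\cA$ onto $\cB$. Thus $|\cA|=|\cB|$, and $mq\le|\cA|\le(m+1)q\le2mq$.

\begin{table}[h]
\caption{The four parts of $\cA+\cB$.}\label{tab:parts}
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
Part & Description & Upper bound on the size\\\hline
$\cA_0+\cB_0$ & $P\times P\times O\times O\times(J+J)$ & $2m^2q$\\\hline
$\cA_0+\cB_1$ & $(P+P)\times O\times O\times P\times(J+\cY)$ & $4m^2q$\\\hline
$\cA_1+\cB_0$ & $O\times(P+P)\times P\times O\times(J+\cY)$ & $4m^2q$\\\hline
$\cA_1+\cB_1$ & $P\times P\times P\times P\times(\cY+\cY)$ & $2m^2q$\\\hline
\end{tabular}
\end{center}
\end{table}

Table \ref{tab:parts} gives $|\cA+\cB|\le12m^2q$, and the set in its first row has at least $m^2q$ elements. This proves the bounds on $|\cA+\cB|/|\cA|$. On the other hand,
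\[
|\cA-\cB|\ge|\cA_1-\cB_1|=m^4|\cY-\cY|\ge m^4q,
\]
whereas
\[
\frac{|\cA+\cB|^3}{|\cA||\cB|}\le\frac{(12m^2q)^3}{(mq)^2}=1728\,m^4q .
\]
Finally, apply the homomorphism $(z_1,\dots,z_5)\mapsto\sum_iz_iT^{i-1}$. For a large integer $T$, it is injective on each of $\cA$, $\cB$, $\cA+\cB$ and $\cA-\cB$. The images of $\cA$ and $\cB$ are the required sets of integers.
\end{proof}

\begin{remark}
Replacing $\cB$ with $-\cB$ gives the same conclusion with sums and differences exchanged. The proof only needs difference bases with $|\cC+\cC|=o(q)$, so the sets of \cite{Ruzsa08} could also be used here.
\end{remark}

\section{Supports of Approximate Equilibria}\label{sec:games}
\subsection{Model}
A $q\times q$ win-lose game has two players, each with $q$ pure strategies, and all its payoffs are $0$ or $1$.

\begin{definition}
A pair $(\alpha,\beta)$ of mixed strategies is an $\epsilon$-well-supported Nash equilibrium if, for each player, every pure strategy used with positive probability earns within $\epsilon$ of the best response payoff against the other player's mixed strategy.
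\end{definition}

For $\epsilon>0$, every game has such an equilibrium with supports of size $O(\epsilon^{-2}\log q)$ \cite{KS}.

\subsection{A Lower Bound}
The next theorem shows that the required support size is $(\log q)^{\Theta(1)}$ for every fixed $0<\epsilon<1$.

\begin{theorem}\label{thm:games}
Fix $0\le\epsilon<1$. For every sufficiently large $q$, there is a $q\times q$ win-lose game in which every $\epsilon$-well-supported Nash equilibrium has a support of size greater than $(\log q)^{(1-\epsilon)/5}$.
\end{theorem}

The passage from equilibria to short directed cycles follows \cite{ANSV}, and the use of sumsets to exclude such cycles follows \cite{AHLNVW}. The improvement comes from the polynomial dependence of $D$ on $\ell$ in Theorem \ref{thm:main}. We also use the following theorem of Chv\'atal and Szemer\'edi \cite{CS}: a digraph with $\nu$ vertices and minimum out-degree at least $d\ge1$ has a directed cycle of length at most $2\nu/(d+1)$.

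\begin{proof}
Let $k=\lfloor4/(1-\epsilon)\rfloor$, $\ell=\lceil(\log q)^{(1-\epsilon)/5}\rceil$ and $D=(8k^5\ell)^k$. Then $D\log\ell=O((\log q)^{4/5}\log\log q)$. For large $q$, we therefore have $q\ge\ell^D$ and $\ell>k^2$. Theorem \ref{thm:main} gives an $\ell$-universal set $\cC\subseteq\ZZ_q$ with $|k\cC|\le q^{1-1/D}\le q/\ell$.

\textbf{The game:} For $j\in[1:k]$, multiplication by $j$ is at most $j$-to-one on $\ZZ_q$, and $|j\cC|\le|k\cC|$. So at most $k^2q/\ell<q$ elements $z$ satisfy $-jz\in j\cC$ for some $j\in[1:k]$. Choose any other $z$, and put $\cA=\cC+z$. Then $\cA$ is $\ell$-universal, and
\begin{equation}\label{eq:girth}
0\notin j\cA\qquad\text{for all } j\in[1:k].
\end{equation}
The first player chooses $x\in\ZZ_q$, and the second chooses $y\in\ZZ_q$. The first receives $1$ exactly when $y-x\in\cA$. The second receives $1$ exactly when $x-y\in\cA$.

\textbf{Analysis:} Suppose that $(\alpha,\beta)$ is an $\epsilon$-well-supported equilibrium in which both supports have size at most $\ell$. By universality, each player has a response with payoff $1$. Hence $\beta(x+\cA)\ge1-\epsilon$ for every $x$ in the support of $\alpha$. Likewise, $\alpha(y+\cA)\ge1-\epsilon$ for every $y$ in the support of $\beta$.

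For a large integer $T$, form a bipartite digraph with $\lceil T\alpha(x)\rceil$ vertices labeled $x$ on one side, and $\lceil T\beta(y)\rceil$ vertices labeled $y$ on the other. Draw an arc from a vertex labeled $a$ to a vertex labeled $a'$ on the opposite side whenever $a'-a\in\cA$. This digraph has at most $2T+2\ell$ vertices, and its minimum out-degree is at least $(1-\epsilon)T$. It therefore has a directed cycle of length
\[
j\le\frac{4(T+\ell)}{(1-\epsilon)T}.
\]
For large $T$, the right-hand side is less than $k+1$, so $j\le k$. The differences of consecutive labels along the cycle lie in $\cA$ and add up to zero. This contradicts \eqref{eq:girth}.
\end{proof}

\section{Conclusion}\label{sec:concl}
Quasi group codes whose index sets are governed by a decision tree were constructed, and covering and packing bounds were proved for them. They show that the Haight--Ruzsa exponent is $\exp(-k^{1+o(1)})$, and that its analogue for $\ell$-universal sets has order $\ell^{-k}$ for each fixed $k$. They were also used to prove that Ruzsa's sum-difference inequality has the optimal exponent, and that well-supported equilibria need polylogarithmic supports for every $\epsilon<1$. The exact order of $\log(1/\delta_k)$, which lies between $k$ and $k\log k$, remains open.

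\appendices
\section{Proof of Lemma \ref{lem:size}}\label{app:size}
\begin{proof}
A node of depth $d\in[0:k-1]$ is determined by a sequence of $d$ ordered splits $(I_0,I_1)$, together with $d$ pairs $(j,b)$. We first count the sequences of $k-1$ ordered splits. Read backwards, such a sequence starts from $k$ singletons and merges an ordered pair of blocks at each step. The number of these sequences is
\[
\prod_{a=2}^ka(a-1)=k!\,(k-1)!.
\]
Every shorter sequence is a prefix of one of them. So there are at most $k!\,(k-1)!\,(kw)^d$ nodes of depth $d$. Since $k!\le k^{k-1}$ and $kw=8k^3$,
\[
|\cT|\le k\cdot k!\,(k-1)!\,(8k^3)^{k-1}=(k!)^2(8k^3)^{k-1}\le(8k^5)^{k-1}=N .
\]
Next, $8k^5\le16^k$ for all $k\ge2$. Indeed, equality holds at $k=2$, and $((k+1)/k)^5\le(3/2)^5<16$. Therefore
\[
3kN\le(8k^5)^k\le2^{4k^2}=\sqrt M. \qedhere
\]
\end{proof}

\section{The Lower Bound in Theorem \ref{thm:main}}\label{app:lower}
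\begin{lem}[\cite{Ruzsa16,Shkredov}]\label{lem:lower}
If $\cA\subseteq\ZZ_q$ is $\ell$-universal, then $|j\cA|\ge q^{1-\ell^{-j}}$ for every $j\ge0$.
\end{lem}
\begin{proof}
For each $\mathbf{d}=(d_2,\dots,d_\ell)\in\ZZ_q^{\ell-1}$, fix an element $a(\mathbf{d})\in\cA$ such that $a(\mathbf{d})+d_t\in\cA$ for all $t\in[2:\ell]$. Let $\cS\subseteq\ZZ_q$, and consider the map
\[
(s,\mathbf{d})\longmapsto\big(s+a(\mathbf{d}),\ s+a(\mathbf{d})+d_2,\ \dots,\ s+a(\mathbf{d})+d_\ell\big)
\]
from $\cS\times\ZZ_q^{\ell-1}$ to $(\cS+\cA)^\ell$. The image determines $\mathbf{d}$, hence $a(\mathbf{d})$, and hence $s$. So the map is injective, and
\[
\frac{|\cS+\cA|}{q}\ge\Big(\frac{|\cS|}{q}\Big)^{1/\ell}.
\]
Applying this $j$ times, starting from $\cS=\{0\}$, gives the lemma.
\end{proof}

\end{document}
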